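\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rk}[Thm]{Remark}
\newtheorem{Ex}{Example}[section]
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}
\title[Rigidity for fully nonlinear elliptic equations]{On the theorems of J\"orgens--Calabi--Pogorelov and Caffarelli--Li for a class of fully nonlinear elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every convex entire solution of $f(\lambda(D^2u))=1$ is a quadratic polynomial if $f$ is symmetric, elliptic and concave, and $(1+\lambda_i)f_i\geq\nu\sum_j\lambda_jf_j$. Neither a growth condition on $u$ nor an algebraic structure of $f$ is needed. The theorem applies to all log-concave symmetric polynomials with nonnegative coefficients and to the concave power means of positive order. It contains the known results for the Monge--Amp\`ere and $k$-Hessian equations. When $\lambda_if_i\geq\nu\sum_j\lambda_jf_j$, we also prove that every convex solution in an exterior domain differs from a quadratic polynomial by $O(|x|^{2-n})$.
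\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
This paper is concerned with convex solutions of the fully nonlinear equation
\begin{equation}\label{eq:main}
f(\lambda(D^2u))=1,
\end{equation}
either in $\mathbb{R}^n$ or outside a bounded set. Here $\lambda(D^2u)$ is the vector of eigenvalues of the Hessian. The function $f$ is smooth and symmetric in an open convex symmetric cone $\Gamma$, where
$$\Gamma_n:=\{\lambda_1,\cdots,\lambda_n>0\}\subset\Gamma\subset\{\lambda_1+\cdots+\lambda_n>0\}.$$
The model cases are the elementary symmetric functions $\sigma_k$ on the G\aa rding cones $\Gamma_k$. In the spirit of Caffarelli, Nirenberg and Spruck \cite{CNS}, we assume that
\begin{equation}\label{eq:increase}
f_i:=\frac{\partial f}{\partial\lambda_i}>0\ \text{ in }\Gamma,\quad i=1,\cdots,n,
\end{equation}
and that
\begin{equation}\label{eq:concave}
\{\lambda\in\Gamma: f(\lambda)\geq1\}\ \text{ is convex}.
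\end{equation}
The second condition holds if $f$ is concave or log-concave.

By the theorem of J\"orgens \cite{J}, Calabi \cite{Ca} and Pogorelov \cite{P}, the convex entire solutions of $\det D^2u=1$ are quadratic. Caffarelli and Li \cite{CL} proved that for $n\geq3$ a convex solution outside a bounded set satisfies
\begin{equation}\label{eq:CL}
\limsup_{|x|\to\infty}|x|^{n-2}\Big|u(x)-\Big(\frac12x^TAx+b\cdot x+c\Big)\Big|<\infty
\end{equation}
for some $A$, $b$ and $c$. These two results are the reason why the exterior Dirichlet problem for \eqref{eq:main} is posed with a quadratic polynomial at infinity, as in the existence theorem of Jiang, Li and Li \cite{JLL} for general $f$. For such $f$ the quadratic behavior is a hypothesis. It is natural to ask whether the equation itself forces it.

Most of the known answers assume a growth condition. Entire solutions of $\sigma_k=1$ with $u\geq c|x|^2-C$ were shown to be quadratic by Bao, Chen, Guan and Ji \cite{BCGJ} in the strictly convex case, and by Hu and Jiao \cite{HJ} in general. Chu and Dinew \cite{CD} treated a class of abstract Hessian operators, also under quadratic growth.

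Without a growth condition, the results known to us concern particular equations. They include those of Yuan \cite{Y} for the special Lagrangian equation, of Chang and Yuan \cite{CY} and Shankar and Yuan \cite{SY} for $\sigma_2$, and of Qiu, Yan, Zhou and Zhu \cite{QYZZ} for $\sigma_k/\sigma_l$ with $k-l\leq2$. See Li, Li and Yuan \cite{LLY} for exterior domains. The closest work to ours is the recent theorem of Zhou and Zhu \cite{ZZ} that convex entire solutions of $\sigma_k=1$ are quadratic for every $k$. Their proof uses the hyperbolicity and the divergence structure of $\sigma_k$, a Jacobi inequality and a constant rank theorem. Their result has been transferred to $\sigma_k+\alpha\sigma_{k-1}$ by Ren and Sun \cite{RS}, and to $\sigma_n/\sigma_k$ by Cao and Jiang \cite{CJ}.

We show that none of this special structure is needed. Apart from \eqref{eq:increase} and \eqref{eq:concave}, we use one inequality for the first derivatives of $f$: there is $\nu>0$ such that
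\begin{equation}\label{eq:U}
(1+\lambda_i)f_i(\lambda)\geq\nu\sum_{j=1}^n\lambda_jf_j(\lambda)\quad\text{on }\{f=1\}\cap\overline{\Gamma}_n,\quad i=1,\cdots,n.
\end{equation}
The ratios $f_i/f_j$ are allowed to be unbounded, even on bounded parts of the level set.

\begin{Def}
A \emph{convex solution} of \eqref{eq:main} in an open set is a $C^2$ function $u$ such that $D^2u\geq0$, $\lambda(D^2u)\in\Gamma$ and \eqref{eq:main} holds at every point.
\end{Def}
Such a solution is smooth, by the $L^p$ estimates for difference quotients and the Schauder theory. Our main result is the following.

\begin{Thm}\label{thm:main}
Assume that $f$ satisfies \eqref{eq:increase}, \eqref{eq:concave} and \eqref{eq:U}. Then every convex solution of \eqref{eq:main} in $\mathbb{R}^n$ is a quadratic polynomial.
\end{Thm}

\begin{Cor}\label{cor:dual}
Let $f>0$ be defined on $\Gamma=\Gamma_n$. If the dual function $f_*(\lambda)=1/f(1/\lambda_1,\cdots,1/\lambda_n)$ satisfies \eqref{eq:increase}, \eqref{eq:concave} and \eqref{eq:U}, then the conclusion of Theorem \ref{thm:main} holds for $f$.
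\end{Cor}

In exterior domains we use the stronger condition
\begin{equation}\label{eq:A}
\Gamma=\Gamma_n\quad\text{and}\quad\lambda_if_i\geq\nu\sum_{j=1}^n\lambda_jf_j\ \text{ on }\{f=1\},\quad i=1,\cdots,n.
\end{equation}

\begin{Thm}\label{thm:ext}
Let $D\subset\mathbb{R}^n$ be bounded, $n\geq3$, and assume that $f$ satisfies \eqref{eq:increase}, \eqref{eq:concave} and \eqref{eq:A}. Then for every convex solution $u$ of \eqref{eq:main} in $\mathbb{R}^n\setminus\overline D$ there are a matrix $A>0$ with $f(\lambda(A))=1$, a vector $b$ and a constant $c$ such that \eqref{eq:CL} holds.
\end{Thm}

\begin{Rk}
Condition \eqref{eq:U} follows from \eqref{eq:increase} and \eqref{eq:concave} when $f$ is a polynomial with nonnegative coefficients. Theorem \ref{thm:main} thus contains the theorems of J\"orgens--Calabi--Pogorelov and Zhou--Zhu, neither of which is used in the proof. Condition \eqref{eq:A} holds for $\sigma_n^\theta g$, where $\theta>0$ is arbitrary and $g$ is any smooth, positive, symmetric, concave function of degree one on $\Gamma_n$. These and other examples are verified in Subsection \ref{subsec:appl}.
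\end{Rk}

\begin{Rk}
Convexity cannot be replaced by admissibility, in view of Warren's examples \cite{W}. We do not settle the conjecture of Chang and Yuan on semiconvex solutions of $\sigma_k=1$, $3\leq k<n$. Our hypotheses do not cover the quotients $\sigma_k/\sigma_l$ with $0<l<k<n$, and we do not know whether Theorem \ref{thm:ext} holds under \eqref{eq:U} alone.
\end{Rk}

The difficulty in Theorem \ref{thm:main} is that the sublevel sets of $u$ might become arbitrarily eccentric, while the equation has no affine invariance with which to normalize them. We make no normalization. A comparison with quadratic polynomials shows that $u$ grows at most polynomially along lines, and a Pogorelov type estimate gives the rough bound $|D^2u|=o(u)$. If a sublevel set is very long in a direction $e$, these two facts allow us to apply the maximum principle in the whole space to a combination of
$$u_{ee},\qquad u_e^2Z^{-\theta}\qquad\text{and}\qquad Z=(x-z)\cdot Du+\text{const}.$$
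This shows that $u_{ee}$ is small, and it is the key step of the paper. For Theorem \ref{thm:ext} we follow the approximation scheme of \cite{CL}. The new ingredient there is an interior Hessian estimate that uses no symmetry of the operator.

Section \ref{sec:2} contains the growth estimates. We prove Theorem \ref{thm:main} and Corollary \ref{cor:dual} in Subsection \ref{subsec:entire}, and Theorem \ref{thm:ext} in Subsection \ref{subsec:ext}. Applications are given in Subsection \ref{subsec:appl}.

From now on eigenvalues are ordered by $\lambda_1\geq\cdots\geq\lambda_n$, and $|A|^2=\tr A^2$. We write $F(A)=f(\lambda(A))$ and
$$\Sigma=\{A\geq0:\lambda(A)\in\Gamma,\ F(A)=1\}.$$

\section{Growth of convex solutions}\label{sec:2}
In this section we assume \eqref{eq:increase}, \eqref{eq:concave} and \eqref{eq:U}. Our goal is Proposition \ref{pro:growth}: an entire solution which tends to infinity grows quadratically and has bounded Hessian.

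We first collect some standard facts. If $\lambda(A)\in\Gamma$, $B\geq A$ and $B\neq A$, then $\lambda(B)\in\Gamma$ and $F(B)>F(A)$. For $A\in\Sigma$ put
$$T(A)=\frac{DF(A)}{\tr(DF(A)A)}.$$
This matrix commutes with $A$, and by \eqref{eq:U},
\begin{equation}\label{eq:T}
\tr(TA)=1,\qquad T\geq\nu(A+I)^{-1}.
\end{equation}
By \eqref{eq:concave} the set of matrices $\{F\geq1\}$ is convex \cite{Da}. Hence $D^2F(A)(N,N)\leq0$ whenever $\tr(TN)=0$. At a diagonal matrix,
\begin{equation}\label{eq:second}
D^2F(N,N)=\sum_{i,j}f_{ij}N_{ii}N_{jj}+2\sum_{i<j}\frac{f_i-f_j}{\lambda_i-\lambda_j}N_{ij}^2,
\end{equation}
where the quotient is read as a limit if $\lambda_i=\lambda_j$. If $\tr(TN)=0$, the diagonal part of $N$ and each symmetric pair of off-diagonal entries satisfy the same constraint. So the first sum and every term of the second sum are nonpositive. In particular, $f_i\geq f_j$ if $\lambda_i\leq\lambda_j$.

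Given a convex solution $u$, let $T=T(D^2u)$ and $Lv=\tr(TD^2v)$. Differentiating the equation, we get for all $e,z\in\mathbb{R}^n$
\begin{equation}\label{eq:L}
Lu=1,\quad Lu_e=0,\quad Lu_{ee}\geq0,\quad L\big((x-z)\cdot Du\big)=2.
\end{equation}

The first lemma says that a large curvature in one direction makes up for a loss in all directions.

\begin{Lem}\label{lem:gain}
Let $A\in\Sigma$ and $\langle(A+I)^{-1}\omega,\omega\rangle=1$. Then
$$F\big((1+t)^{-\nu/2}A+t\,\omega\otimes\omega\big)>1\quad\text{for all }t>0.$$
\end{Lem}

\begin{proof}
Denote the matrix by $B(t)$. Since $B(t)+I\leq A+I+t\,\omega\otimes\omega$, we have $\langle(B(t)+I)^{-1}\omega,\omega\rangle\geq(1+t)^{-1}$. At any $t\geq0$ with $F(B(t))=1$, \eqref{eq:T} therefore gives
$$\tr\big(T(B(t))B'(t)\big)\geq\frac{\nu}{1+t}-\frac{\nu}{2(1+t)}>0.$$
Thus $F(B(t))$ starts from $1$ and has positive derivative whenever it equals $1$. The lemma follows.
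\end{proof}

We deduce a gradient bound, which plays the role of the Alexandrov estimate for the Monge--Amp\`ere equation.

\begin{Lem}\label{lem:grad}
Let $u\geq0$ be a convex solution in a convex domain. Suppose that $S=\{u\leq2h\}$ is compact and $u(x)\leq h$, where $h>0$.
\begin{enumerate}
\item[(i)] If $A\in\Sigma$, $\Lambda\geq1$ and
\begin{equation}\label{eq:shape}
\langle A(y-z),y-z\rangle\leq\Lambda h\quad\text{for all }y,z\in S,
\end{equation}
then $\langle(A+I)^{-1}Du(x),Du(x)\rangle\leq64(2\Lambda)^{2/\nu}h$.
\item[(ii)] There is $A\in\Sigma$ satisfying \eqref{eq:shape} with $\Lambda=96n^2$.
\end{enumerate}
\end{Lem}

\begin{proof}
Replacing $u$ by $u(\sqrt h\,\cdot)/h$, we may take $h=1$.

(i) We may assume that $Du(x)=\rho\,\omega$, with $\rho>0$ and $\omega$ as in Lemma \ref{lem:gain}. Let $l\leq u$ be the tangent affine function at $x$, and set
$$q(y)=1+\frac{l(y)}4+\frac{l(y)^2}{128}+\frac{\langle A(y-x),y-x\rangle}{4\Lambda}.$$
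On the compact set $S'=S\cap\{l\geq-8\}$ we have $l\leq2$, and hence $q<2$. On $S'\cap\{l=-8\}$ we have $q<0$. Also $q(x)>u(x)$, because $l(x)=u(x)\in[0,1]$. So the minimum of $u-q$ over $S'$ is negative, and it is attained where $u<2$ and $l>-8$. This is a local minimum, at which
$$D^2u\geq\frac{A}{2\Lambda}+\frac{\rho^2}{64}\,\omega\otimes\omega.$$
Since $F(D^2u)=1$, Lemma \ref{lem:gain} forces $(1+\rho^2/64)^{-\nu/2}>(2\Lambda)^{-1}$. This proves (i).

(ii) By John's lemma there is an ellipsoid $E=\{\langle B(y-y_0),y-y_0\rangle\leq1\}$ in the interior of $S$ whose concentric dilation by $2n$ contains $S$. The function $u-3\langle B(y-y_0),y-y_0\rangle$ is nonnegative at $y_0$ and negative on $\partial E$. At its maximum point in $E$, the matrix $A=D^2u$ satisfies $A\leq6B$. This gives \eqref{eq:shape} with $\Lambda=6(4n)^2$.
\end{proof}

The next estimate is of Pogorelov type. The division of the indices into two groups is that of Chou and Wang \cite{CW}; see also \cite{SUW}.

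\begin{Lem}\label{lem:pog}
Let $u\geq0$ be a convex solution in a convex domain, with $S=\{u\leq h\}$ compact. Then
$$|D^2u|\leq C(n,\nu)\Big(1+\frac1h\max_S|Du|^2\Big)\quad\text{on }\{u\leq h/2\}.$$
\end{Lem}

\begin{proof}
Again let $h=1$. Put $\eta=1-u$, $K=1+\max_S|Du|^2$ and $a=1/(4K)$. Consider the maximum of
$$G=4\log\eta+\log u_{\xi\xi}+\frac a2|Du|^2$$
over $\{u<1\}$ and unit vectors $\xi$. At the maximum we may assume that $D^2u$ and $T=\mathrm{diag}(T_i)$ are diagonal and that $\xi=e_1$. Then
\begin{gather}
\frac{4u_i}{\eta}=\frac{u_{11i}}{\lambda_1}+au_i\lambda_i,\label{eq:first}\\
0\geq-\frac4\eta+\frac{Lu_{11}}{\lambda_1}+a\sum_iT_i\lambda_i^2-\sum_iT_iX_i,\qquad X_i:=\frac{4u_i^2}{\eta^2}+\frac{u_{11i}^2}{\lambda_1^2}.\notag
\end{gather}
Let $J=\{i:T_i>4T_1\}$. From \eqref{eq:second} and $\lambda_i\geq0$,
$$\frac{Lu_{11}}{\lambda_1}\geq\frac32\sum_{i\in J}T_i\frac{u_{11i}^2}{\lambda_1^2}.$$
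Identity \eqref{eq:first} gives the two bounds
$$X_i\leq\frac32\frac{u_{11i}^2}{\lambda_1^2}+\frac12a^2K\lambda_i^2,\qquad X_i\leq\frac{36K}{\eta^2}+2a^2K\lambda_i^2.$$
Using the first for $i\in J$ and the second for $i\notin J$, we obtain
$$\frac{T_1\lambda_1^2}{8K}\leq\frac4\eta+\frac{144nKT_1}{\eta^2}.$$
If $\lambda_1\geq1$, then $T_1\lambda_1\geq\nu/2$ by \eqref{eq:T}. In all cases, therefore, $\eta\lambda_1\leq CK$ at the maximum point. It follows that $\eta^4\lambda_1\leq CK$ in $S$.
\end{proof}

For the rest of this section, $u$ is a convex solution in $\mathbb{R}^n$ with
\begin{equation}\label{eq:norm}
u(0)=0,\qquad Du(0)=0,\qquad\lim_{|x|\to\infty}u(x)=\infty.
\end{equation}

\begin{Lem}\label{lem:rough}
There is $C_0=C_0(n,\nu)>0$ such that
\begin{equation}\label{eq:doubling}
(x-z)\cdot Du(x)\leq C_0\big(u(x)+u(z)+|x-z|^2\big)\quad\text{for all }x,z.
\end{equation}
Moreover,
\begin{equation}\label{eq:littleo}
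|D^2u(x)|=o(u(x))\quad\text{as }|x|\to\infty.
\end{equation}
\end{Lem}

\begin{proof}
Let $h>u(x)+u(z)$ and take $A$ from Lemma \ref{lem:grad}(ii). By part (i) and the Cauchy--Schwarz inequality,
$$(x-z)\cdot Du(x)\leq C\sqrt h\,\langle(A+I)(x-z),x-z\rangle^{1/2}\leq C(h+|x-z|^2).$$
This proves \eqref{eq:doubling}. Next, $\{u\leq2h\}$ contains a ball $B_{r(h)}(0)$ with $r(h)\to\infty$ as $h\to\infty$. By \eqref{eq:shape}, $|A|\leq Ch/r(h)^2=o(h)$. Hence
$$\max_{\{u\leq h\}}|Du|^2\leq Ch(1+|A|)=o(h^2),$$
and Lemma \ref{lem:pog} with $h=2u(x)$ gives \eqref{eq:littleo}.
\end{proof}

We come to the key estimate. It says that $u_{ee}$ is small if $u$ is small on a long segment of direction $e$.

\begin{Lem}\label{lem:key}
There are $\theta\in(0,1)$ and $C$, depending only on $n$ and $\nu$, with the following property. Let $|e|=1$, $\ell,h>0$ and $u(2\ell e)\leq h\leq\ell^2$. Put
$$Z(x)=(x-\ell e)\cdot Du(x)+2h.$$
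Then for all $\eta\in(0,1)$ and $x\in\mathbb{R}^n$,
\begin{equation}\label{eq:key}
u_{ee}(x)\leq\eta+\frac C\eta\Big(\frac h{\ell^2}\Big)^{\theta}\frac{Z(x)}h.
\end{equation}
\end{Lem}

\begin{proof}
Let $z=\ell e$. By convexity, $u(z)\leq h$ and
$$Z\geq u-u(z)+2h\geq u+h.$$

We first bound $u_e$ in terms of $Z$. By \eqref{eq:doubling}, the function $g=u+h+|x-z|^2$ satisfies $(x-z)\cdot Dg\leq pg$, where $p=C_0+2$. Since $g(z\pm\ell e)\leq3\ell^2$, it follows that
$$u(z\pm se)\leq3\ell^2(s/\ell)^p\quad\text{for }s\geq\ell.$$
Convexity also gives, for every $s>0$,
$$s|u_e(x)|\leq(x-z)\cdot Du(x)+\max_\pm u(z\pm se).$$
If $Z\leq\ell^2$, we take $s=\ell$ and get $|u_e|\leq Z/\ell$. If $Z\geq\ell^2$, we take $s=\ell(Z/\ell^2)^{1/p}$ and get $|u_e|\leq4Z/s$. With $\theta=1-2/p$, both cases yield
\begin{equation}\label{eq:ue}
u_e^2\leq16\,\ell^{-2\theta}Z^{1+\theta}\quad\text{in }\mathbb{R}^n.
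\end{equation}

Now set
$$W=(h/Z)^\theta u_e^2,\qquad\delta=32(h/\ell^2)^\theta.$$
By \eqref{eq:ue}, $0\leq W\leq\delta Z/2$. Using \eqref{eq:L}, we compute
\begin{align*}
Z^\theta L(u_e^2Z^{-\theta})={}&2\langle TDu_e,Du_e\rangle-\frac{4\theta u_e}{Z}\langle TDu_e,DZ\rangle\\
&+\frac{\theta(1+\theta)u_e^2}{Z^2}\langle TDZ,DZ\rangle-\frac{2\theta u_e^2}{Z}\\
\geq{}&\frac{2(1-\theta)}{1+\theta}\langle TDu_e,Du_e\rangle-\frac{2u_e^2}{Z}.
\end{align*}
Let $e^i$ be the components of $e$ in an eigenbasis of $D^2u$. By \eqref{eq:T} and the convexity of $t^2/(1+t)$,
$$\langle TDu_e,Du_e\rangle\geq\nu\sum_i\frac{\lambda_i^2}{1+\lambda_i}(e^i)^2\geq\frac{\nu u_{ee}^2}{1+u_{ee}}.$$
Combining these inequalities with \eqref{eq:ue} and $h/Z\leq1$, we arrive at
\begin{equation}\label{eq:LW}
L(W-\delta Z)\geq(1-\theta)\nu\,\frac hZ\,\frac{u_{ee}^2}{1+u_{ee}}-3\delta.
\end{equation}

Consider
$$\Phi=u_{ee}+\frac ah(W-\delta Z),\qquad a=\frac{12}{(1-\theta)\nu\eta}.$$
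By \eqref{eq:littleo} and $W-\delta Z\leq-\delta u/2$, the function $\Phi$ tends to $-\infty$ at infinity. Let $\bar x$ be a maximum point. There $L\Phi\leq0$ and $Lu_{ee}\geq0$, so the right side of \eqref{eq:LW} is nonpositive. If $u_{ee}(\bar x)\geq\eta$, then at $\bar x$
$$u_{ee}\leq\frac2\eta\,\frac{u_{ee}^2}{1+u_{ee}}\leq\frac{a\delta Z}{2h},$$
and so $\Phi(\bar x)\leq0$. Otherwise $\Phi(\bar x)\leq\eta$. Hence $\Phi\leq\eta$ in $\mathbb{R}^n$, which implies \eqref{eq:key}.
\end{proof}

\begin{Pro}\label{pro:growth}
Let $u$ be a convex solution in $\mathbb{R}^n$ satisfying \eqref{eq:norm}. Then there is $c>0$ such that $u(x)\geq c|x|^2$ for large $|x|$, and $D^2u$ is bounded.
\end{Pro}

\begin{proof}
Suppose that $u(2\ell_je_j)=o(\ell_j^2)$, where $\ell_j\to\infty$ and the unit vectors $e_j$ converge to $e$. Apply Lemma \ref{lem:key} with $h_j=u(2\ell_je_j)+\ell_j$. Then $h_j/\ell_j^2\to0$. For fixed $x$ the ratio $Z(x)/h_j$ stays bounded, because $h_j\geq\ell_j$. Letting $j\to\infty$ and then $\eta\to0$, we get $u_{ee}\equiv0$. This contradicts \eqref{eq:norm}.

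So $\{u\leq2h\}\subset B_{C\sqrt h}$ for large $h$. Thus \eqref{eq:shape} holds for the fixed matrix $A=D^2u(0)$, with $\Lambda$ independent of $h$. Lemma \ref{lem:grad}(i) gives $|Du|^2\leq Ch$ on $\{u\leq h\}$, and Lemma \ref{lem:pog} bounds $D^2u$.
\end{proof}

\section{Proofs of the main theorems and some applications}\label{sec:3}
\subsection{Proof of Theorem \ref{thm:main}}\label{subsec:entire}
Under our hypotheses a Hessian bound does not make the equation uniformly elliptic, so the Evans--Krylov theorem cannot be quoted. We do use its basic idea, which is to look at an extreme value of the Hessian; compare \cite{CaY}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1. Reduction to \eqref{eq:norm}.} The closure of $Du(\mathbb{R}^n)$ is convex, and its relative interior lies in $Du(\mathbb{R}^n)$; see \cite[\S23]{R}. Take as origin a point whose gradient is in this relative interior, and subtract the tangent affine function there. Then $Du(\mathbb{R}^n)$ spans a subspace $V$ and contains a neighborhood of $0$ in $V$. Hence $u$ is constant along $V^\perp$ and tends to infinity on $V$. Since $0\notin\Gamma$, we have $m=\dim V\geq1$.

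On $V$ the function $u$ solves the equation given by $f(\lambda_1,\cdots,\lambda_m,0,\cdots,0)$. The corresponding slice of $\Gamma$ contains a nonnegative vector, and therefore all positive vectors of $\mathbb{R}^m$. Conditions \eqref{eq:increase}, \eqref{eq:concave} and \eqref{eq:U} pass to this slice. So we may assume \eqref{eq:norm}. By Proposition \ref{pro:growth}, $D^2u$ is bounded, and $T\geq c_0I$ for some $c_0>0$.

Let $A$ maximize $|M+I|$ over the closure of $D^2u(\mathbb{R}^n)$, and put
$$\phi=\tr\big((A+I)(A-D^2u)\big),\qquad\psi=|Du-Ax|^2.$$
The choice of $A$ and \eqref{eq:L} give
\begin{equation}\label{eq:phi}
\phi\geq\tfrac12|D^2u-A|^2,\qquad\inf\phi=0,\qquad L\phi\leq0.
\end{equation}
Moreover $L\psi=2\tr\big(T(D^2u-A)^2\big)$, so that
\begin{equation}\label{eq:psi}
2c_0|D^2u-A|^2\leq L\psi\leq4\phi\tr T.
\end{equation}

\emph{Step 2. We show that $A>0$ and $\psi=o(|x|^2)$.} Let $u_R(x)=R^{-2}u(Rx)$, and define $\phi_R$, $\psi_R$ and $L$ from $u_R$ as above. Relations \eqref{eq:phi} and \eqref{eq:psi} still hold. The family $\{u_R\}$ is precompact in $C^1_{\rm loc}$. Let $U$ be any limit as $R\to\infty$.

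Fix $p\in\mathbb{R}^n$ and put $w=u_R-p\cdot x$. By Proposition \ref{pro:growth}, there is $r$ such that $w\geq1$ on $\partial B_r$ for all large $R$. Given $\alpha\geq1$, set
$$K=e^{\alpha|p|r}+1,\quad\delta=\frac1{4r^2},\quad\Lambda=\alpha K,\quad\Lambda'=\frac{2\Lambda K}\delta,$$
and consider
$$\Theta=e^{-\alpha w}+\delta|x|^2-\Lambda\psi_R-\Lambda'\phi_R\quad\text{in }\overline B_r.$$
On $\partial B_r$ we have $\Theta\leq e^{-1}+1/4<3/4$. Choose $y$ with $\Lambda'\phi(y)<1/8$. Then $\Theta(y/R)>3/4$ for large $R$, so $\Theta$ has a positive maximum at an interior point $\bar x$. At this point $\Lambda\psi_R+\Lambda'\phi_R\leq K$, and hence
$$\psi_R\leq\frac1\alpha,\qquad\phi_R\leq\frac\delta{2\Lambda}.$$
By \eqref{eq:phi} and \eqref{eq:psi}, $L(\delta|x|^2-\Lambda\psi_R-\Lambda'\phi_R)\geq0$ at $\bar x$. Therefore
$$0\geq Le^{-\alpha w}\geq\alpha e^{-\alpha w}\big(\alpha c_0|Dw|^2-1\big)\quad\text{at }\bar x.$$
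Thus $|Du_R(\bar x)-p|^2\leq(c_0\alpha)^{-1}$ and $|Du_R(\bar x)-A\bar x|^2\leq\alpha^{-1}$.

Letting $R\to\infty$ and then $\alpha\to\infty$, we find $x\in\overline B_r$ with $DU(x)=p=Ax$. As $p$ is arbitrary, $A$ is invertible and $DU(x)=Ax$ for all $x$. This holds for every limit $U$, which proves the claim.

\emph{Step 3.} Let $|\xi|=1$ and $a,\varepsilon>0$. By Step 2 and Proposition \ref{pro:growth}, $\psi-\varepsilon u\to-\infty$ at infinity. So $u_{\xi\xi}+a(\psi-\varepsilon u)$ attains its maximum. At a maximum point, \eqref{eq:L} and \eqref{eq:psi} give $2c_0|D^2u-A|^2\leq\varepsilon$. Consequently,
$$u_{\xi\xi}+a(\psi-\varepsilon u)\leq\langle A\xi,\xi\rangle+\sqrt{\frac{\varepsilon}{2c_0}}+a\max(\psi-\varepsilon u)\quad\text{in }\mathbb{R}^n.$$
Let $a\to0$ and then $\varepsilon\to0$. We obtain $D^2u\leq A$. Since $A>0$ is a limit of Hessians of $u$, we have $F(A)=1$. Strict monotonicity now gives $D^2u\equiv A$.
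\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dual}]
Assume $u(0)=0$ and $Du(0)=0$, and let $v:\mathbb{R}^n\to[0,\infty]$ be the Legendre transform of $u$. It is lower semicontinuous and has compact sublevel sets. The open set $\Omega=Du(\mathbb{R}^n)$ is the interior of $\{v<\infty\}$, and $v$ has no subgradient outside $\Omega$. In $\Omega$ it is a convex solution for $f_*$.

The proof of Lemma \ref{lem:grad} applies to $v$. Indeed, the ellipsoid $E$ lies in $\Omega$, and a local minimum point of $v-q$ lies in $\Omega$ because $Dq$ is a subgradient there. So \eqref{eq:doubling} holds in $\Omega$, and $v$ is bounded on every bounded segment $[0,y)\subset\Omega$. By Lemma \ref{lem:grad}, $Dv$ is bounded there too. Then $y$ is a limit of $Du(x_j)$ with $x_j$ bounded, and so $y\in\Omega$. Hence $\Omega=\mathbb{R}^n$. By Theorem \ref{thm:main}, $v$ is quadratic, and so is $u$.
\end{proof}

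\subsection{Proof of Theorem \ref{thm:ext}}\label{subsec:ext}
Assume \eqref{eq:increase}, \eqref{eq:concave} and \eqref{eq:A}. Every ray in $\Gamma_n$ meets $\{f=1\}$ exactly once, and transversally. We replace $f$ by the function which is homogeneous of degree one and has the same level set. It is concave by \eqref{eq:concave}. Then $F$ belongs to the class $\mathcal F_\nu$ of smooth, positive, concave functions of degree one on the positive definite matrices such that
$$DF(A)\geq\nu F(A)A^{-1}.$$
We do not require members of $\mathcal F_\nu$ to be rotation invariant. The class is thus preserved by $F\mapsto tF(P^T\cdot P)$, for $t>0$ and invertible $P$. Varying one eigenvalue of $\lambda_nI$ or of $\lambda_1I$ and using monotonicity, we see that
\begin{equation}\label{eq:power}
\lambda_1^{\nu}\lambda_n^{1-\nu}\leq\frac{F(A)}{F(I)}\leq\lambda_1^{1-\nu}\lambda_n^{\nu},\qquad\lambda=\lambda(A).
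\end{equation}

Lemmas \ref{lem:gain} and \ref{lem:grad} use no symmetry. For $F\in\mathcal F_\nu$ their proofs work with $A$ in place of $A+I$. By the Cauchy--Schwarz inequality, there is then $C_1=C_1(n,\nu)\geq1$ such that every convex solution $w\geq0$ with $\{w\leq2h\}$ compact satisfies
\begin{equation}\label{eq:G}
|Dw(x)\cdot(y-z)|\leq C_1h\quad\text{if }w(x)\leq h\text{ and }w(y),w(z)\leq2h.
\end{equation}
For a convex function $v$ we write
$$b_x(y)=v(y)-v(x)-Dv(x)\cdot(y-x),\qquad S(x,t)=\{b_x\leq t\}.$$

\begin{Pro}\label{pro:affine}
Let $F\in\mathcal F_\nu$, and let $v$ be a convex solution of $F(D^2v)=1$ in a convex domain. Suppose that $S(z,1)$ is compact, has diameter at most $d$, and contains a ball of radius $1/d$. Then
$$C^{-1}I\leq D^2v\leq CI\ \text{ in }B_{2r}(z),\qquad[D^2v]_{C^\alpha(B_r(z))}\leq C,$$
where $B_{2r}(z)\subset S(z,1)$, and $r,\alpha,C>0$ depend only on $n$, $\nu$ and $d$.
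\end{Pro}

\begin{proof}
\emph{Step 1.} We first prove an engulfing property, analogous to the one for Monge--Amp\`ere sections \cite{GH}. Let $\varepsilon=1/(8C_1)$ and $\rho=\varepsilon/(2C_1)$. We claim that if $S(x,t)$ is compact and $x'\in S(x,\rho t)$, then
\begin{equation}\label{eq:engulf}
x'+\frac{\rho}{1+C_1}\big(S(x,t)-x'\big)\subset S(x',\rho t)\subset S(x,t/2).
\end{equation}
We may assume $x=0$, $v=b_0$ and $t=1$. By \eqref{eq:G}, $b_{x'}\leq1+C_1$ on $S(0,1)$, and the first inclusion follows by convexity.

If the second inclusion fails, there is $y\in S(x',\rho)$ with $v(y)=1/2$. The function $w=(1-\varepsilon)b_{x'}+\varepsilon v\geq0$ differs from $v$ by an affine function. The set $\{w\leq\varepsilon\}$ lies in $S(0,1)$ and contains $x'$ and $y$. By \eqref{eq:G} for $v$ with $h=\rho$,
$$w(0)\leq b_{x'}(0)\leq C_1\rho=\varepsilon/2.$$
Since $Dw(0)=-(1-\varepsilon)Dv(x')$, inequality \eqref{eq:G} for $w$ gives $|Dv(x')\cdot(y-x')|\leq C_1\varepsilon$. Then
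$$\tfrac12=v(y)=b_{x'}(y)+v(x')+Dv(x')\cdot(y-x')\leq2\rho+C_1\varepsilon\leq\tfrac14,$$
a contradiction.

\emph{Step 2.} Fix a unit vector $e$. For a compact section $S(x,t)$ let $N(x,t)=t/\ell^2$, where $\ell$ is the length of its longest chord parallel to $e$. We claim that
\begin{equation}\label{eq:vee}
v_{ee}(x)\leq C(n,\nu)N(x,t).
\end{equation}
Normalize as in Step 1. Let $m$ be the maximum of $v_{ee}$ on $S(0,\rho)$, attained at $x'$. For $\kappa\in(0,1)$ consider
$$\Phi=v_{ee}+\frac{v_e^2}{2\nu\rho\kappa}-\frac{m}{\rho}v\quad\text{on }S(0,\rho).$$
On this set $v_e^2\leq C_1^2N(0,1)$, by \eqref{eq:G}. On its boundary $v_{ee}-mv/\rho\leq0$. At an interior maximum of $\Phi$, the inequality $L(v_e^2)\geq2\nu v_{ee}$ and \eqref{eq:L} give $v_{ee}\leq\kappa m$. In either case, returning to the original variables,
\begin{equation}\label{eq:iterate}
v_{ee}(x)\leq\kappa\,v_{ee}(x')+\frac C\kappa N(x,t).
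\end{equation}
By \eqref{eq:engulf}, $S(x',\rho t)\subset S(x,t)$ and $N(x',\rho t)\leq C_2N(x,t)$, where $C_2=(1+C_1)^2/\rho$. Take $\kappa=1/(2C_2)$ and iterate \eqref{eq:iterate}, with $(x',\rho t)$ in place of $(x,t)$. All the points so obtained lie in the compact set $S(x,t)$, where $v_{ee}$ is bounded. Summing the geometric series gives \eqref{eq:vee}.

\emph{Step 3.} By \eqref{eq:engulf} and \eqref{eq:vee}, $D^2v\leq CI$ on $S(z,\rho)$. By \eqref{eq:G}, $|Db_z|\leq C$ on this set, so it contains a ball $B_{2r}(z)$. The function $b_z-|y-z|^2/(2d^2)$ has an interior minimum in $S(z,1)$, whence $F(I)\leq d^2$. Now \eqref{eq:power} bounds $D^2v$ from below on $S(z,\rho)$. The equation is therefore uniformly elliptic there, and the Evans--Krylov estimate \cite[Chapter 6]{CC} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ext}]
\emph{Step 1. Extension.} Modify $u$ in a ball containing $\overline D$ so that it is smooth in $\mathbb{R}^n$. For large $K$, the function $u+K\sqrt{1+|x|^2}$ is convex. Hence
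$$m(e)=\lim_{t\to\infty}u(x+te)/t\in(-\infty,\infty]$$
exists, is independent of $x$, and is lower semicontinuous and positively homogeneous. Using segments and lines which avoid the ball, we see that $m(e+e')\leq m(e)+m(e')$ for linearly independent $e,e'$, and that $m(e)+m(-e)>0$ for $e\neq0$. So $m$ is the support function of a convex set with nonempty interior.

After subtracting a linear function from $u$, we have $m(e)\geq3c|e|$ for some $c>0$. Difference quotients of a convex function are monotone, so compactness of the unit sphere gives $u\geq2c|x|$ for large $|x|$. Let $q_0=K'+c\sqrt{1+|x|^2}$, with $K'$ so large that $q_0>u+1$ on the closed ball. A regularized maximum of $u$ and $q_0$ has positive definite Hessian in $\mathbb{R}^n$ and equals $u$ near infinity.

We may therefore assume that $D^2u>0$ in $\mathbb{R}^n$, that $u(0)=0$ and $Du(0)=0$, and that $F(D^2u)=1$ outside a ball $B$. The sets $\Omega_h=\{u<h\}$ are bounded, smooth and uniformly convex. Below, $h$ is large and the constants do not depend on it.

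\emph{Step 2. Approximation.} By \eqref{eq:power}, $f$ vanishes on $\partial\Gamma_n$ and tends to infinity when any one variable does. For a concave elliptic symmetric $f$ with these properties, the Dirichlet problem with smooth data in a smooth uniformly convex domain has a smooth admissible solution \cite{CNS}. Let $v_h$ solve $F(D^2v_h)=1$ in $\Omega_{2h}$, with $v_h=u$ on the boundary. We claim that
\begin{equation}\label{eq:approx}
|u-v_h|\leq C\sqrt h\quad\text{in }\Omega_{2h}.
\end{equation}

If $\Omega_{2h}$ contains a ball of large radius $s$, it contains a ball of radius $s/4$ disjoint from $B$. As in Lemma \ref{lem:grad}(ii), $D^2u\leq Chs^{-2}I$ somewhere in the latter ball. The equation gives $s\leq C\sqrt h$. By John's lemma there is thus a unit vector $\omega$ with $|x\cdot\omega|\leq C\sqrt h$ in $\Omega_{2h}$.

Let $q=K\sqrt{1+(x\cdot\omega)^2}$. By \eqref{eq:power}, we can fix $K$ independently of $\omega$ so that in $\overline B$ we have $F(D^2u+D^2q)>1$, while $D^2u-D^2q$ is not positive definite. By strict monotonicity, neither $D^2v_h\geq D^2u+D^2q$ nor $D^2v_h\leq D^2u-D^2q$ can hold at any point, inside or outside $B$. So $u+q-v_h$ and $v_h-u+q$ attain their maxima on $\partial\Omega_{2h}$. This proves \eqref{eq:approx}.

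\emph{Step 3. The sets $\Omega_h$ are comparable to balls.} Choose a linear map $P_h$ such that $P_h^{-1}\Omega_h$ lies between concentric balls of radii $1$ and $n$. The functions
$$w_1(y)=v_h(P_hy)/h,\qquad w_2(y)=v_{2h}(P_hy)/h$$
solve an equation of the class $\mathcal F_\nu$. Let $z_i$ be the minimum point of $w_i$. By \eqref{eq:approx}, the section $S(z_i,1)$ of $w_i$ lies between $P_h^{-1}\Omega_{h/2}$ and $P_h^{-1}\Omega_{3h/2}$. By convexity, $\frac12\Omega_h\subset\Omega_{h/2}$ and $\Omega_{3h/2}\subset\frac32\Omega_h$. So Proposition \ref{pro:affine} applies with $d=3n$.

Since $w_i(0)-w_i(z_i)\leq Ch^{-1/2}$, the lower Hessian bound shows that $z_i\to0$. Hence the estimates of Proposition \ref{pro:affine} hold for both $w_i$ in $B_{r/2}(0)$. There $|w_1-w_2|\leq Ch^{-1/2}$. By interpolation, $|D^2w_1(0)-D^2w_2(0)|\leq Ch^{-\gamma}$ for some $\gamma>0$. It follows that
$$(1-Ch^{-\gamma})D^2v_h(0)\leq D^2v_{2h}(0)\leq(1+Ch^{-\gamma})D^2v_h(0).$$
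Along $h=2^j$, the matrices $D^2v_h(0)$ therefore stay between two positive multiples of $I$. So all singular values of $P_h$ are comparable to $\sqrt h$, and for these $h$,
\begin{equation}\label{eq:round}
C^{-1}I\leq D^2v_h\leq CI\quad\text{in }B_{c\sqrt h}(0)\subset\Omega_{2h}.
\end{equation}

\emph{Step 4. Conclusion.} Let $R=|x|$ be large, and take the least $h=2^j$ with $c\sqrt h\geq4R$. Then $0\leq u\leq CR^2$ in $B_{4R}$, and $|Du|\leq CR$ in $B_{2R}$. Define $b_x$ from $u$. For $|y-x|=R/2$, convexity, \eqref{eq:approx} and \eqref{eq:round} give
$$b_x(y)\geq u(x)+u(y)-2u\Big(\frac{x+y}2\Big)\geq2c'R^2-CR$$
with $c'>0$. Thus $\{b_x\leq c'R^2\}$ lies in $B_{R/2}(x)$, where the equation holds. Lemma \ref{lem:pog}, applied to $b_x$, gives $|D^2u(x)|\leq C$. By \eqref{eq:power}, $D^2u$ then ranges in a compact convex set of positive definite matrices. On this set $F$ is smooth, concave and uniformly elliptic.

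By the theorem of Li, Li and Yuan \cite[Theorem 2.1]{LLY}, a smooth solution with bounded Hessian of a smooth, concave, uniformly elliptic equation outside a ball in $\mathbb{R}^n$, $n\geq3$, equals a quadratic polynomial plus $O(|x|^{2-n})$, with the corresponding decay of derivatives. This gives \eqref{eq:CL} and $D^2u\to A$. In particular, $A>0$ and $F(A)=1$.
\end{proof}

\subsection{Some applications}\label{subsec:appl}
We finally check the structure conditions for several families of equations.

\begin{Ex}[Polynomial equations]
Let $f=P$ be a symmetric polynomial of degree $d$ with nonnegative coefficients, not necessarily homogeneous, which satisfies \eqref{eq:increase} and \eqref{eq:concave}. Then \eqref{eq:U} holds.

Indeed, let $P(\lambda)=1$ with $\lambda\in\Gamma\cap\overline\Gamma_n$. Then $P(0)<1$ and $\sum_j\lambda_jP_j\leq d$. Some nonconstant term of $P$ has its value in $[c,1]$, where $c>0$ depends only on $P$. One of the variables in this term satisfies $\lambda_j\leq C$. For this index, $\lambda_jP_j\geq c$ and $P_j\geq c/C$. If $\lambda_i\leq\lambda_j$, then $P_i\geq P_j\geq c/C$, as noted after \eqref{eq:second}. If $\lambda_i\geq\lambda_j$, then $\lambda_iP_i\geq\lambda_jP_j\geq c$, by the symmetry of $P$ and the inequality
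$$(a-b)(\lambda_i^a\lambda_j^b-\lambda_i^b\lambda_j^a)\geq0.$$
This proves \eqref{eq:U}.

For $P=\sigma_k$ and $\Gamma=\Gamma_k$ we recover \cite{J,Ca,P,ZZ}. Taking $\Gamma=\Gamma_n$, we obtain the following: \emph{if a nonconstant symmetric polynomial $P$ with nonnegative coefficients is log-concave in $\Gamma_n$, then every entire solution of $P(\lambda(D^2u))=1$ with $D^2u>0$ is quadratic.} This applies to all symmetric Lorentzian polynomials \cite{BH}, which need not be hyperbolic. Among them are the normalized Schur polynomials \cite{HMMS}.
\end{Ex}

\begin{Ex}[Power means]
Let $f=\sum_i\lambda_i^p$ on $\Gamma_n$, with $0<p\leq1$. On $\{f=1\}$ we have $\lambda_i\leq1$, and so $f_i\geq p=\sum_j\lambda_jf_j$. By Theorem \ref{thm:main} and Corollary \ref{cor:dual}, every entire solution of
$$\tr\big((D^2u)^p\big)=1,\qquad D^2u>0,$$
is quadratic whenever $0<|p|\leq1$. Corollary \ref{cor:dual} also recovers the theorem of \cite{CJ}, since the dual of $\sigma_n/\sigma_k$ is $\sigma_{n-k}$.
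\end{Ex}

\begin{Ex}[Weighted Hessian quotients]
Let $1\leq l<k\leq n$ and $0\leq s<1$. The function
$$f=\frac{\sigma_k}{\sigma_l^{\,s}}=\Big(\frac{\sigma_k}{\sigma_l}\Big)^s\sigma_k^{1-s}$$
is elliptic, log-concave and homogeneous of degree $k-sl$ in $\Gamma_k$. On $\{f=1\}\cap\overline\Gamma_n$, monotonicity gives $\lambda_k\leq C$. Since $\sigma_k\leq\binom nk\lambda_1\cdots\lambda_k$ there, we have
$$(\lambda_i+\lambda_k)f_i\geq(1-s)(\lambda_i+\lambda_k)\frac{\partial_i\sigma_k}{\sigma_k}\geq(1-s)\binom nk^{-1}.$$
Hence \eqref{eq:U} holds, and the convex entire solutions of $\sigma_k/\sigma_l^{\,s}=1$ are quadratic.
\end{Ex}

\begin{Ex}[Equations of Monge--Amp\`ere type]
Let $g$ be any smooth, positive, symmetric, concave function on $\Gamma_n$ which is homogeneous of degree one. Such a function is nondecreasing in each variable. For every $\theta>0$, the function $f=\sigma_n^\theta g$ is log-concave and satisfies \eqref{eq:A} with $\nu=\theta/(n\theta+1)$. Thus both Theorem \ref{thm:main} and Theorem \ref{thm:ext} apply to
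$$(\det D^2u)^\theta\,g(\lambda(D^2u))=1.$$
For classical solutions of these equations, prescribing a quadratic polynomial at infinity as in \cite{JLL} excludes nothing, and the remainder always decays at least like $|x|^{2-n}$.
\end{Ex}

\end{document}
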